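\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[margin=1.00 in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{ques}{Question}
\numberwithin{thm}{section}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\voct}{v_{\mathrm{oct}}}
\newcommand{\vtet}{v_{\mathrm{tet}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Horoball forests and hyperbolic volumes of links with many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a finite-volume hyperbolic 3-manifold with $n\ge 5$ cusps, orientable or not, the cusp neighborhoods of volume $\pi/2$ are embedded and pairwise disjoint. It follows that the volume is at least $1.8409\,n$. The best linear bound previously available was Adams's $1.0149\,n$, from 1988, and no constant above $2.03$ is valid for all $n\ge5$. As a consequence, an orientable hyperbolic 3-manifold with $n\ne3$ cusps has volume at least $n\voct/2$, where $\voct\approx3.66386$ is the volume of the regular ideal octahedron, with equality for exactly three manifolds. This gives half of the growth rate conjectured by Agol. For links in thickened surfaces $S_g\times I$ with $g\ge2$, the bound $1.8409\,n$ holds for every $n$. The main tool is an elementary inequality for forests of horoballs.
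\end{abstract}

\maketitle

\section{Introduction}

Much of the study of hyperbolic links consists of comparing volume with quantities that can be counted in a picture. Crossings give upper bounds. A link in $S^3$ has volume at most $\voct\approx3.66386$ per crossing. For links in thickened surfaces $S_g\times I$ with $g\ge2$ and totally geodesic boundary, Adams, Calderon, and Mayer \cite{ACM} proved that the volume per crossing takes a dense set of values in $[0,2\voct]$. The left endpoint is $0$ because twisting adds many crossings and little volume.

Components, on the other hand, give lower bounds. In 1988, Adams \cite{Ada88} proved that a hyperbolic 3-manifold with $n$ cusps has volume at least $n\vtet$, where $\vtet\approx1.01494$ is the volume of the regular ideal tetrahedron. Let $v_n$ be the least volume of an orientable hyperbolic 3-manifold with $n$ cusps. Cao and Meyerhoff \cite{CM} showed that $v_1=2\vtet$, Agol \cite{Ago10b} that $v_2=\voct$, and Yoshida \cite{Yos} that $v_4=2\voct$. Cyclic covers of the Whitehead link complement give $v_n\le(n-1)\voct$ for $n\ge2$, and Agol conjectured that
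\begin{equation}\label{eq:agol}
\lim_{n\to\infty} v_n/n=\voct
\end{equation}
\cite[Conjecture 4.1]{Ago10b}. To our knowledge, Adams's inequality has remained the best lower bound for large $n$.

In this paper we give a universal size for the cusps of a manifold that has many of them. Throughout, hyperbolic manifolds are connected and complete, and they may be non-orientable unless we say otherwise.

\begin{maintheorem}[cf.\ Theorem \ref{thm:cusps}]\label{main:cusps}
In a finite-volume hyperbolic 3-manifold with at least five cusps, the open horoball neighborhoods of volume $\pi/2$ of all the cusps are embedded and pairwise disjoint.
\end{maintheorem}

The classical constant for simultaneously embedded cusps of an orientable manifold is $\sqrt3/4\approx0.433$ \cite{Mey}. Combining Theorem \ref{main:cusps} with the horoball packing bound of B\"or\"oczky gives our main result.

\begin{maintheorem}[cf.\ Theorem \ref{thm:volume} and Corollary \ref{cor:half}]\label{main:volume}
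A finite-volume hyperbolic 3-manifold $M$ with $n\ge5$ cusps satisfies
\[
\vol(M)\ \ge\ \frac{\pi\vtet}{\sqrt3}\,n\ =\ (1.8409\ldots)\,n .
\]
Consequently, if $M$ is orientable and has $n\ne3$ cusps, then $\vol(M)\ge n\voct/2$. Equality holds exactly for the complements of the Whitehead link, the $(-2,3,8)$ pretzel link, and the link $8^4_2$.
\end{maintheorem}

The number five is sharp, since the first inequality fails for each $n\le4$. The minimally twisted $5$-chain link shows that neither $\pi/2$ nor $\pi\vtet/\sqrt3$ can be increased by as much as $11$ percent. We do not prove Agol's conjecture \eqref{eq:agol}. Theorem \ref{main:volume} gives slightly more than half of the predicted growth rate, where the previous bound gave about $28$ percent of it.

In thickened surfaces there are no small exceptions.

\begin{maintheorem}[cf.\ Theorem \ref{thm:surfaces} and Proposition \ref{prop:chain}]\label{main:surfaces}
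Every hyperbolic link in $S_g\times I$, with $g\ge2$ and totally geodesic boundary, has volume at least $\pi\vtet/\sqrt3$ per component. There are such links whose volumes per component tend to $\voct$.
\end{maintheorem}

The closest earlier work concerns a single cusp. Extending a lemma of Agol, Culler, and Shalen \cite{ACS}, Agol \cite[Lemma 3.1]{Ago10a} showed that a maximal cusp has volume at least $\pi$ if its group and an element realizing a self-tangency generate a free product. He paired this with the fact, derived from \cite{JS}, that such a subgroup is a free product unless it has finite covolume. We follow the same plan for two different cusps.

Agol's estimate passes through the density theorem for Kleinian groups, Dehn filling, and the paradoxical decompositions of \cite{CS92, ACCS}, and he remarks that there should be a more direct argument. Theorem \ref{thm:forest} is one. It uses only that a finite forest has no more edges than vertices, and it applies to any number of cusps, including Klein bottle cusps. For groups that are free, a different argument avoiding paradoxical decompositions was given by Balacheff and Merlin \cite{BM}.

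\para{Outline}
Section \ref{sec:forests} proves the inequality for forests of horoballs. Section \ref{sec:pairs} supplies the forests: a dimension count shows that any two cusp groups generate a free product. We deduce Theorems \ref{main:cusps} and \ref{main:volume} in Section \ref{sec:volumes}. Section \ref{sec:density} treats thickened surfaces and lists some open questions.

\section{Horoball forests}\label{sec:forests}

In this section $H$ is any torsion-free discrete group of isometries of $\HH$. After computing the volume of the intersection of two horoballs (Lemma \ref{lem:lens}), we bound the cusp volume of $H$ from below in terms of any $H$-invariant forest (Theorem \ref{thm:forest}).

\subsection{Two horoballs}

Horoballs are taken to be closed. If $B$ and $B'$ have distinct centers, we write $d(B,B')$ for the signed distance between $\partial B$ and $\partial B'$ along the geodesic joining the centers. It is negative exactly when the interiors of $B$ and $B'$ meet.

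Let $H_B$ be the stabilizer of $B$ in $H$, and set
\[
V(B)=\vol(B/H_B).
\]
For $R\ge0$, the closed $R$-neighborhood $B^R$ of $B$ is a horoball with the same stabilizer, and
\begin{equation}\label{eq:scaling}
V(B^R)=e^{2R}\,V(B),\qquad d(B^R,B'^R)=d(B,B')-2R .
\end{equation}

\begin{lem}\label{lem:lens}
If $d(B,B')=-t\le0$, then $\vol(B\cap B')=\pi(e^t-1-t)$.
\end{lem}

\begin{proof}
In the upper half-space model, with height coordinate $y$, we may take $B=\{y\ge1\}$. Then $B'$ is a Euclidean ball of diameter $e^t$ resting on the boundary plane. Its cross-section at height $y$ is a disk of Euclidean area $\pi y(e^t-y)$. Hence
\[
\vol(B\cap B')=\int_1^{e^t}\frac{\pi y(e^t-y)}{y^3}\,dy=\pi(e^t-1-t).\qedhere
\]
\end{proof}

\subsection{The forest inequality}

A \emph{horoball forest} for $H$ is a graph without cycles whose vertices are horoballs with distinct centers, which is invariant under $H$, and which has finitely many $H$-orbits of vertices and of edges. The horoballs are allowed to overlap. The \emph{length} of an edge $\{B,B'\}$ is $d(B,B')$.

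\begin{thm}\label{thm:forest}
Let $F$ be a horoball forest for $H$. Let $B_1,\dots,B_k$ represent the orbits of vertices, and let $d_1,\dots,d_l$ be the lengths of representatives of the orbits of edges. Then
\[
\sum_{i=1}^k V(B_i)\ \ge\ \pi\sum_{j=1}^l e^{-d_j}.
\]
\end{thm}

\begin{proof}
We first note that edges have trivial stabilizers. An isometry preserving the unordered pair $\{B,B'\}$ fixes the point midway between $\partial B$ and $\partial B'$ on the geodesic joining the centers, and $H$ acts freely on $\HH$.

Fix $R>0$ with $2R\ge d_j$ for all $j$. For $x\in\HH$, let $F_x$ be the subgraph of $F$ spanned by the vertices $B$ with $x\in B^R$. Let $\nu(x)$ and $\varepsilon(x)$ be its numbers of vertices and edges. Since $F_x$ is a forest,
\begin{equation}\label{eq:count}
\varepsilon(x)\le\nu(x),
\end{equation}
the inequality being trivial when $\nu(x)=\infty$.

We integrate \eqref{eq:count} over a measurable fundamental domain $D$ for $H$. The vertices in the orbit of $B_i$ are indexed by $H/H_{B_i}$, so they contribute
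\[
\sum_{h\in H/H_{B_i}}\vol(D\cap hB_i^R)=\vol(B_i^R/H_{B_i})=e^{2R}\,V(B_i)
\]
to $\int_D\nu$. An edge $\{B,B'\}$ belongs to $F_x$ exactly when $x\in B^R\cap B'^R$. Its translates are indexed by $H$, so together they contribute $\vol(B^R\cap B'^R)$ to $\int_D\varepsilon$. By \eqref{eq:scaling} and Lemma \ref{lem:lens}, we obtain
\[
e^{2R}\sum_{i=1}^kV(B_i)\ \ge\ \pi\sum_{j=1}^l\left(e^{2R-d_j}-1-2R+d_j\right).
\]
Dividing by $e^{2R}$ and letting $R\to\infty$ finishes the proof.
\end{proof}

When $k=l=1$ and $d_1=0$, this recovers Agol's bound \cite[Lemma 3.1]{Ago10a}.

\section{Pairs of cusps}\label{sec:pairs}

We now construct horoball forests in finite-volume manifolds. We first recall three facts about Kleinian groups and their representations. We then use them to show that two cusp groups satisfy no relation (Proposition \ref{prop:free}).

\subsection{Cores and representation varieties}

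The first fact is a standard consequence of the compact core theorems of Scott \cite{Sco} and McCullough \cite{McC}.

\begin{lem}\label{lem:core}
Let $H$ be a finitely generated, torsion-free, non-elementary discrete group of isometries of $\HH$.
\begin{enumerate}
\item $H$ is the fundamental group of a compact aspherical 3-manifold $N\subset\HH/H$. In particular, $\chi(H)=\chi(N)$ is an integer.
\item Suppose that $H$ preserves orientation. Then every torus in $\partial N$ is incompressible, and $N$ can be chosen to have one boundary torus for each rank two cusp of $\HH/H$. If $\HH/H$ has infinite volume, then $\chi(N)<0$.
\end{enumerate}
\end{lem}

For the last assertion, recall that $\partial N$ contains no spheres and that $\chi(N)=\chi(\partial N)/2$. So if $\chi(N)\ge0$, then $\partial N$ consists of incompressible tori. Each of these cuts off a cusp, and the volume is finite.

The second fact is Thurston's dimension estimate. We use the form in \cite[Proposition 3.2.1 and Corollary 1.5.3]{CS83}.

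\begin{thm}[Thurston]\label{thm:dimension}
Let $N$ be a compact orientable 3-manifold with $t$ boundary tori. Let $\rho\colon\pi_1(N)\to\SL$ be an irreducible representation which sends the group of no boundary torus into $\{\pm I\}$. Then each irreducible component of $\Hom(\pi_1(N),\SL)$ containing $\rho$ has dimension at least $t-3\chi(N)+3$.
\end{thm}

The holonomy of an orientable hyperbolic 3-manifold lifts to $\SL$ \cite[Proposition 3.1.1]{CS83}, so Theorem \ref{thm:dimension} applies to the cores in Lemma \ref{lem:core}(2).

The third fact is the simplest case of Richardson's theorem on commuting varieties.

\begin{thm}[\cite{Ric}]\label{thm:commuting}
The variety $\Hom(\ZZ^2,\SL)$ is irreducible of dimension $4$.
\end{thm}

\subsection{Free products of cusp groups}

Let $M=\HH/\Gamma$ have finite volume. A \emph{cusp point} is the fixed point $p$ of a parabolic element of $\Gamma$. Its stabilizer $\Gamma_p$ preserves every horoball centered at $p$. It is the fundamental group of a torus or a Klein bottle, so it has two generators and its orientation-preserving subgroup is $\ZZ^2$.

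We call $M$ \emph{ample} if no finite-index subgroup of $\Gamma$ can be generated by four elements.

\begin{lem}\label{lem:ample}
If $M$ has at least five cusps, or if $\dim H_1(M;\mathbb{Q})\ge5$, then $M$ is ample.
\end{lem}

\begin{proof}
Both hypotheses pass to finite covers, so it is enough to show that either one prevents $\Gamma$ from having four generators. This is clear for the second.

For the first, write $M$ as the interior of a compact manifold $\overline M$ with $n\ge5$ boundary components. Each is a torus or a Klein bottle, so $H_1(\partial\overline M;\ZZ/2)$ has dimension $2n$. By Poincar\'e--Lefschetz duality, its image in $H_1(\overline M;\ZZ/2)$ has dimension $n$. Thus $\Gamma$ needs at least $n$ generators.
\end{proof}

\begin{prop}\label{prop:free}
Let $M$ be ample, and let $p\ne q$ be cusp points.
\begin{enumerate}
\item If $q\notin\Gamma p$, then the natural homomorphism $\Gamma_p*\Gamma_q\to\Gamma$ is injective.
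\item If $q=gp$ with $g\in\Gamma$, then the natural homomorphism $\Gamma_p*\langle g\rangle\to\Gamma$ is injective.
\end{enumerate}
\end{prop}

For orientable $M$, part (2) is contained in the argument of \cite[Section 3]{Ago10a}. We prove the two parts together.

\begin{proof}
Let $G$ be the free product in question, let $H\le\Gamma$ be its image, and let $K$ be the kernel of $G\to H$. Let $H^+$ be the orientation-preserving subgroup of $H$, and let $m\in\{1,2\}$ be its index. The preimage $G^+$ of $H^+$ has index $m$ in $G$ and contains $K$. We will show that $G^+$ and $H^+$ have the same representations in $\SL$.

\para{The structure of $G^+$}
The group $G$ acts without inversions on its Bass--Serre tree $T$, freely and transitively on the edges. The vertex set is $G/\Gamma_p\sqcup G/\Gamma_q$ in case (1). In case (2) we regard $G$ as an HNN extension of $\Gamma_p$ over the trivial group, so that the vertex set is $G/\Gamma_p$.

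The graph $T/G^+$ is connected and has $m$ edges. Let $a$ be its number of vertices. Each vertex stabilizer in $G^+$ is the orientation-preserving part of a cusp group, so it is $\ZZ^2$. Hence $G^+$ is the free product of $a$ copies of $\ZZ^2$ and a free group of rank $m-a+1$. By Theorem \ref{thm:commuting}, the variety $\Hom(G^+,\SL)$ is irreducible, and
\begin{equation}\label{eq:dimG}
\dim\Hom(G^+,\SL)=4a+3(m-a+1)=a+3m+3 .
\end{equation}

\para{The core of $H^+$}
The group $H$ contains $\Gamma_p$ and $\Gamma_q$, so it is non-elementary. It is generated by four elements, so it has infinite index in $\Gamma$. Therefore $\HH/H^+$ has infinite volume, and the core $N$ of $H^+$ given by Lemma \ref{lem:core} has $\chi(N)<0$. Since $\chi(N)=m\chi(H)$ and $\chi(H)$ is an integer, in fact
\[
\chi(N)\le-m .
\]

The stabilizer of $p$ in $H$ is $\Gamma_p$. Because $K\le G^+$, we have bijections
\[
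G^+\backslash G/\Gamma_p\ \longleftrightarrow\ H^+\backslash H/\Gamma_p\ \longleftrightarrow\ \{H^+\text{-orbits in }Hp\}.
\]
In case (1) the same holds for $q$, and $Hp$ is disjoint from $Hq$. Thus the $a$ vertices of $T/G^+$ give $a$ distinct rank two cusps of $\HH/H^+$, and $\partial N$ contains at least $a$ tori. Applying Theorem \ref{thm:dimension} to a lift of the holonomy gives
\begin{equation}\label{eq:dimH}
\dim\Hom(H^+,\SL)\ \ge\ a+3m+3 .
\end{equation}

\para{Comparing dimensions}
Since $H^+=G^+/K$, we may identify $\Hom(H^+,\SL)$ with the Zariski closed subset of $\Hom(G^+,\SL)$ consisting of representations that kill $K$. By \eqref{eq:dimG}, \eqref{eq:dimH}, and irreducibility, this subset is everything. It remains to find one faithful representation of $G^+$.

Consider the two groups of unipotent matrices acting by $z\mapsto z+\omega$ and by $z\mapsto z/(\omega z+1)$, where $\omega\in3\ZZ[i]$. Nontrivial elements of the first send $\{|z|<1\}$ into $\{|z|>1\}\cup\{\infty\}$, and nontrivial elements of the second do the reverse. By the ping-pong lemma, they generate a copy of $\ZZ^2*\ZZ^2$ in $\SL$. In this group, the conjugates of the first factor by distinct elements of the second generate their own free product. So $\SL$ contains every finite free product of copies of $\ZZ^2$ and $\ZZ$, and in particular it contains $G^+$. Hence $K$ is trivial.
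\end{proof}

Together with the forest inequality, this limits how far two cusps can overlap. For a horoball $B$ centered at a cusp point $p$, we write $V(B)=\vol(B/\Gamma_p)$.

\begin{coro}\label{cor:pair}
Let $M$ be ample, and let $B$ and $B'$ be horoballs centered at distinct cusp points $p$ and $q$.
\begin{enumerate}
\item If $q\notin\Gamma p$, then $V(B)+V(B')\ge\pi e^{-d(B,B')}$.
\item If $B'=gB$ for some $g\in\Gamma$, then $V(B)\ge\pi e^{-d(B,B')}$.
\end{enumerate}
\end{coro}

\begin{proof}
Let $H$ be $\langle\Gamma_p,\Gamma_q\rangle$ in case (1) and $\langle\Gamma_p,g\rangle$ in case (2). Let $F$ be the graph whose edges are the pairs $\{hB,hB'\}$ for $h\in H$. The stabilizers of $B$ and $B'$ in $H$ are $\Gamma_p$ and $\Gamma_q$. So by Proposition \ref{prop:free}, $F$ is the Bass--Serre tree of $H$, and in particular it is a horoball forest. It has one orbit of edges. It has two orbits of vertices in case (1) and one in case (2). Theorem \ref{thm:forest} now gives both inequalities.
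\end{proof}

\section{Volumes of manifolds with many cusps}\label{sec:volumes}

In this section we prove the cusp and volume bounds, and then compare them with known examples.

\begin{thm}\label{thm:cusps}
Let $M$ be an ample finite-volume hyperbolic 3-manifold, for instance one with at least five cusps. Then the open horoball neighborhoods of volume $\pi/2$ of the cusps of $M$ are embedded and pairwise disjoint.
\end{thm}

\begin{proof}
For each cusp point $p$, let $B_p$ be the unique horoball centered at $p$ with $V(B_p)=\pi/2$. By uniqueness, $gB_p=B_{gp}$ for all $g\in\Gamma$. Let $p\ne q$ be cusp points, and put $d=d(B_p,B_q)$.

If $q\notin\Gamma p$, then Corollary \ref{cor:pair}(1) gives $\pi\ge\pi e^{-d}$, so $d\ge0$. If $q\in\Gamma p$, then Corollary \ref{cor:pair}(2) gives $\pi/2\ge\pi e^{-d}$, so $d\ge\log2$. Thus the horoballs $B_p$ form a $\Gamma$-invariant family with disjoint interiors, which is the assertion.
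\end{proof}

To pass from cusp volume to volume we use B\"or\"oczky's packing theorem, as Meyerhoff \cite{Mey} and Adams \cite{Ada88} did.

\begin{thm}[\cite{Bor}]\label{thm:packing}
In a finite-volume hyperbolic 3-manifold $M$, pairwise disjoint embedded horoball neighborhoods of the cusps have total volume at most $\frac{\sqrt3}{2\vtet}\vol(M)$.
\end{thm}

\begin{thm}\label{thm:volume}
An ample finite-volume hyperbolic 3-manifold $M$ with $n$ cusps satisfies
\[
\vol(M)\ge\frac{\pi\vtet}{\sqrt3}\,n .
\]
In particular, this holds whenever $n\ge5$.
\end{thm}

\begin{proof}
Theorems \ref{thm:cusps} and \ref{thm:packing} give $\frac{\pi n}{2}\le\frac{\sqrt3}{2\vtet}\vol(M)$. The last statement follows from Lemma \ref{lem:ample}.
\end{proof}

The constant $\pi\vtet/\sqrt3=1.8409\ldots$ is slightly larger than $\voct/2=1.8319\ldots$. We can therefore join our bound to the known results for small $n$ and obtain a sharp inequality.

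\begin{coro}\label{cor:half}
Let $M$ be an orientable finite-volume hyperbolic 3-manifold with $n\ne3$ cusps. Then $\vol(M)\ge n\voct/2$. Equality holds if and only if $M$ is the complement of the Whitehead link, the $(-2,3,8)$ pretzel link, or $8^4_2$.
\end{coro}

\begin{proof}
For $n=0$ there is nothing to prove. For $n\ge5$ the inequality is strict by Theorem \ref{thm:volume}. For $n=1$ it is strict because $\vol(M)\ge2\vtet>\voct/2$ by \cite{CM}. For $n=2$, the least volume is $\voct$, attained exactly by the first two links \cite{Ago10b}. For $n=4$, the least volume is $2\voct$, attained exactly by $8^4_2$ \cite{Yos}.
\end{proof}

The case $n=3$ must be excluded, since the hyperbolic $3$-chain link $6^3_1$ has volume $5.333\ldots<3\voct/2$. This link, the Whitehead link, $8^4_2$, and the Gieseking manifold (one cusp, volume $\vtet$) show that the volume bound fails for each of $n=1,2,3,4$. By Theorem \ref{thm:packing}, so does the cusp bound.

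The minimally twisted $5$-chain link has volume $10\vtet$ (see \cite{KPR}). So no constant larger than $2\vtet=2.0298\ldots$ works in Theorem \ref{thm:volume}. By Theorem \ref{thm:packing}, no constant larger than $\sqrt3$ works in Theorem \ref{thm:cusps}. In both cases the ratio to our constant is $2\sqrt3/\pi<1.11$. Table \ref{table} gives the comparison for some small values of $n$.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|| c | c | c | c ||}
\hline
$n$ & $\max(n\vtet,\,2\voct)$ & Theorem \ref{thm:volume} & Minimally twisted $n$-chain link\\
\hline\hline
5 & 7.32 & 9.20 & 10.15\\ \hline
6 & 7.32 & 11.04 & 14.66\\ \hline
7 & 7.32 & 12.88 & 19.80\\ \hline
8 & 8.11 & 14.72 & 24.09\\ \hline
10 & 10.14 & 18.40 & 32.55\\ \hline
\end{tabular}
\medskip
\caption{Lower bounds for $v_n$ from \cite{Ada88, Yos} and from this paper, and the values conjectured in \cite{Ago10b}.}
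\label{table}
\end{table}

Because Theorem \ref{thm:cusps} controls all the cusps at once, it also applies to simultaneous Dehn filling.

\begin{coro}
Let $M$ be an orientable finite-volume hyperbolic 3-manifold with at least five cusps. One can exclude at most $14$ slopes on each cusp so that every filling of some or all of the cusps along the remaining slopes is hyperbolic.
\end{coro}

\begin{proof}
The neighborhoods in Theorem \ref{thm:cusps} have boundary area $\pi$. Exclude the slopes of length at most $6$ on these tori. The remaining fillings are hyperbolic by the $6$-theorem \cite{Ago00, Lac} and geometrization. Two excluded slopes on one torus have intersection number at most $36/\pi$, hence at most $11$. By \cite[Lemma 8.2]{Ago00}, a set of slopes whose pairwise intersection numbers are less than a prime $P$ has at most $P+1$ elements. Take $P=13$.
\end{proof}

\section{Volume per component in thickened surfaces}\label{sec:density}

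We return to the links studied in \cite{ACM}. Let $S_g$ be a closed orientable surface of genus $g\ge2$. We call a link $L\subset S_g\times I$ hyperbolic if its complement has a finite-volume hyperbolic structure with totally geodesic boundary. We write $\vol(L)$ for the volume of this structure and $n(L)$ for the number of components. We bound $\vol(L)/n(L)$ from below, give examples within a factor of two of the bound, and end with some questions.

\begin{thm}\label{thm:surfaces}
Let $L\subset S_g\times I$ be a hyperbolic link. The open cusp neighborhoods of volume $\pi/2$ of its components are embedded, and they are disjoint from each other and from the boundary. Moreover,
\[
\frac{\vol(L)}{n(L)}\ \ge\ \frac{\pi\vtet}{\sqrt3}\ >\ \frac{\voct}{2}.
\]
\end{thm}

\begin{proof}
Doubling the complement of $L$ along its boundary gives a hyperbolic manifold $M$ with $2n(L)$ cusps and volume $2\vol(L)$. It is the complement of a link in $S_g\times S^1$, so $\dim H_1(M;\mathbb{Q})\ge2g+1\ge5$. By Lemma \ref{lem:ample}, $M$ is ample, and Theorem \ref{thm:volume} gives the volume bound.

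By Theorem \ref{thm:cusps}, the open cusp neighborhoods of volume $\pi/2$ in $M$ are embedded and disjoint. The reflection of $M$ in the doubling surfaces carries each of them to a different one. So none of them meets those surfaces.
\end{proof}

For the examples we use the covers of the Whitehead link behind Agol's conjecture, together with Adams's belted sum \cite{Ada85}. The starting point is a hyperbolic link with a component that bounds a disk meeting the rest of the link twice. Such links are constructed in \cite[Section 5]{ACM}.

\begin{prop}\label{prop:chain}
Suppose that a hyperbolic link $L\subset S_g\times I$ has a component bounding a twice-punctured disk. Then there are hyperbolic links $L_k\subset S_g\times I$ with $\vol(L_k)/n(L_k)\to\voct$.
\end{prop}

\begin{proof}
Take the $k$-fold cyclic cover of $S^3$ branched over one component of the Whitehead link. The linking number is zero, so the preimage of the link consists of the branch axis and $k$ other components. Its complement has volume $k\voct$, and the axis bounds a twice-punctured disk.

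By \cite{Ada85}, this disk and the given one can be taken totally geodesic, and any two totally geodesic thrice-punctured spheres are isometric. Cut the two complements along these disks and glue them to each other to form the belted sum. The result is the complement of a hyperbolic link $L_k\subset S_g\times I$, with $\vol(L_k)=\vol(L)+k\voct$. Only components meeting the two disks are cut and rejoined, so $n(L_k)-k$ is bounded.
\end{proof}

The remaining factor of two has a simple source. In effect, we use one orbit of edges for every two cusps. A forest of tangencies with one orbit of edges per cusp would double our constant to $3.6818\ldots$. This exceeds $\voct$, so the Whitehead covers show that such a forest need not exist. The argument of Proposition \ref{prop:free} stops at two cusps for a similar reason: three cusp groups can satisfy a relation, as they do when the cusps are joined by a thrice-punctured sphere.

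We close with three questions.

\begin{ques}
Can the volume forced by relations among cusp groups be added to the bound from Theorem \ref{thm:forest} so as to prove Agol's conjecture \eqref{eq:agol}?
\end{ques}

\begin{ques}
What is the largest constant, necessarily in $[\pi/2,\sqrt3\,]$, for which Theorem \ref{main:cusps} holds?
\end{ques}

\begin{ques}
Does every hyperbolic link in $S_g\times I$ with $g\ge2$ have volume at least $\voct$ per component?
\end{ques}

\end{document}
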